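\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\FF}{\mathrm{F}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tH}{\widetilde H}
\newcommand{\tC}{\widetilde C}
\newcommand{\hK}{\widehat K}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
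\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rel}{Rel}

\title[Finiteness properties for Bieri--Strebel groups]{Finiteness properties for the Bieri--Strebel groups of a compact interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n$, we characterize the Bieri--Strebel groups $G([0,\ell];A,P)$ that are of type $\FP_n$ and those that are of type $\FF_n$, with no restriction on the slopes or the breakpoints. In particular, for coprime $p>q>1$, the group $F\left(\frac pq\right)$ is finitely generated and not finitely presented. The group $F(\lambda)$, with slopes the powers of a real number $\lambda>1$, is of type $\FP_\infty$ exactly when $\lambda$ is an algebraic integer, and finitely presented exactly when $\lambda$ is a Perron number.
\end{abstract}

\maketitle

\section*{Introduction}

Thompson's group $F$ is finitely presented, and in fact of type $\FF_\infty$ \cite{BG}. Bieri and Strebel \cite{BS} placed it in a large family of groups $G(I;A,P)$, made of the piecewise-linear homeomorphisms of an interval $I$ with slopes in a group $P$ and breaks in a module $A$. They determined which of these groups are finitely generated when $I$ is a line or a half-line. For a compact interval they found three necessary conditions, and left open whether they suffice.

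For compact intervals, positive answers have come one family at a time, from good descriptions of the elements by subdivisions or tree pairs. Brown \cite{brown} and Stein \cite{stein} obtained type $\FF_\infty$ when $P$ is generated by finitely many integers, and Cleary \cite{cleary1,cleary2} did so for certain quadratic units. Winstone found presentations for further quadratic slopes, and also showed that tree pairs are not always available; see \cite{mol}. Burillo and Felipe \cite{BF} proved that $F\left(\frac32\right)$ is generated by two elements, and left open whether it is finitely presented. For the discontinuous relatives of these groups, modelled on $V$, Tanner \cite{tanner} characterized finite generation of the derived subgroup.

Here we settle finite generation, finite presentation and all the properties $\FP_n$ and $\FF_n$, for all $A$ and $P$. It turns out that $F\left(\frac32\right)$ is not finitely presented, and that the three conditions of Bieri and Strebel have to be completed with a fourth one. The family contains groups of type $\FF_n$ and not $\FP_{n+1}$ for each $n$. It also contains groups, such as $F(\sqrt2)$, which are of type $\FP_\infty$ and not finitely presented, a phenomenon first found by Bestvina and Brady \cite{BB}. The proofs use no tree pairs and, unlike \cite{BF}, they do not give the least number of generators.

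The main theorem is stated at the end of a background section. In Section \ref{s:trans} we move the problem to the real line. The next three sections introduce two families of complexes and relate their homology to the properties $\FP_n$. Finite generation and finite presentation need separate arguments, given in Sections \ref{s:fg} and \ref{s:fp}. The last section works out the criterion for cyclic and for rational groups of slopes.

\section{Background}

Let $P\neq1$ be a subgroup of $(0,\infty)$ and let $A\neq0$ be a submodule of $\RR$ over the group ring $\ZZ P$. Then $A$ is dense in $\RR$. Finite endpoints of intervals are always taken in $A$. A \emph{PL map} is an increasing, continuous, piecewise-linear map on an interval, which has slopes in $P$ and finitely many breaks, all in $A$, and which sends points of $A$ into $A$. We write $G(J)=G(J;A,P)$ for the group of PL homeomorphisms of $\RR$ supported in $J$. We fix $\ell>0$ in $A$ and put $G=G[0,\ell]$. Maps are composed from right to left, and modules are left modules.

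The \emph{affine group} $\Gamma=A\rtimes P$ consists of the maps $x\mapsto px+a$. It contains the translations $\tau_a$ and the homotheties $h_{a,p}(x)=a+p(x-a)$. We split $h_{a,p}=l_{a,p}r_{a,p}$, where $l_{a,p}$ is supported to the left of $a$ and $r_{a,p}$ to the right. Let $A_0$ be the subgroup of $A$ generated by the numbers $(p-1)a$. The homotheties generate $\Gamma_0=A_0\rtimes P$. We will also use the monoids $P_{\le1}=P\cap(0,1]$ and $\Gamma_{\le1}=A\rtimes P_{\le1}$.

We need two results of Bieri and Strebel \cite[Theorem A4.1 and Proposition B6.1]{BS}.
\begin{itemize}
\item[(BS1)] For $a<b$ and $a'<b'$, there is a PL map from $[a,b]$ onto $[a',b']$ if and only if $b-a\equiv b'-a'$ modulo $A_0$.
\item[(BS2)] If $G$ is finitely generated, then $P$ is finitely generated, $A$ is a finitely generated $\ZZ P$-module, and $A/A_0$ is finite.
\end{itemize}

A module is of type $\FP_n$ if it has a free resolution whose first $n+1$ terms are finitely generated. A group or monoid is of type $\FP_n$ if the trivial module $\ZZ$ is. For groups, $\FP_1$ and $\FF_1$ both mean finitely generated, and $\FF_n$ for $n\geq2$ means finitely presented and $\FP_n$. These properties pass to extensions, ascending HNN extensions and subgroups of finite index.

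Call a directed system of modules \emph{null} if its limit is zero. By the Bieri--Eckmann criterion \cite[Theorem 1.3]{bieri}, each of the following is equivalent to a module $M$ over a ring $R$ being of type $\FP_n$.
\begin{itemize}
\item[(BE1)] $\varinjlim\Ext^i(M,Q_\alpha)=0$ for all $i\le n$ and all null systems $(Q_\alpha)$.
\item[(BE2)] For all products of copies of $R$, the map $\Tor_i(\prod R,M)\to\prod\Tor_i(R,M)$ is bijective for $i<n$ and surjective for $i=n$.
\end{itemize}

We can now state our result. A group written as a subscript of a module denotes coinvariants.

\begin{thm}\label{main}
Let $n\geq1$. The group $G([0,\ell];A,P)$ is of type $\FP_n$ if and only if
\begin{itemize}
\item[(a)] $A/A_0$ is finite,
\item[(b)] the group $\Gamma$ is of type $\FP_n$,
\item[(c)] the monoid $\Gamma_{\le1}$ is of type $\FP_{n-1}$, and
\item[(d)] the abelian group $(\ext^{n+1}A)_P$ is finitely generated.
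\end{itemize}
For $n\geq2$, it is of type $\FF_n$ if and only if, in addition,
\begin{itemize}
\item[(e)] the additive semigroup $A\cap(0,\infty)$ is generated by finitely many $P$-orbits.
\end{itemize}
\end{thm}

Condition (c) says that the character $-\log(\text{slope})$ lies in the Bieri--Renz invariant $\Sigma^{n-1}(\Gamma;\ZZ)$ of \cite{BR}, and it is empty for $n=1$. Thus $G$ is finitely generated if and only if the three conditions in (BS2) hold and $(\ext^2A)_P$ is finitely generated.

For a real number $\lambda>1$, put $F(\lambda)=G([0,1];\ZZ[\lambda,\lambda^{-1}],\langle\lambda\rangle)$. Recall that $\lambda$ is a \emph{Perron number} if it is an algebraic integer whose other conjugates all have modulus less than $\lambda$.

\begin{crl}\label{cyclic}
Let $\lambda>1$.
\begin{enumerate}
\item $F(\lambda)$ is finitely generated if and only if $\lambda$ is an algebraic integer, or an algebraic number that is not conjugate to $\lambda^{-1}$.
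\item $F(\lambda)$ is of type $\FP_2$ if and only if $\lambda$ is an algebraic integer. It is then of type $\FP_\infty$.
\item $F(\lambda)$ is finitely presented if and only if $\lambda$ is a Perron number. It is then of type $\FF_\infty$.
\end{enumerate}
\end{crl}

\begin{crl}\label{rational}
Let $P\neq1$ be a finitely generated group of positive rationals and let $A$ be the ring it generates. Let $\Pi$ be the set of primes $q$ whose valuation $v_q\colon P\to\ZZ$ is not zero. Then $G$ is finitely generated. It is of type $\FF_n$ if and only if it is of type $\FP_n$, if and only if $0$ is not a convex combination of $n$ or fewer of the $v_q$, $q\in\Pi$.
\end{crl}

Both sides of Theorem \ref{main} imply the three conditions in (BS2). \emph{We assume these three conditions in Sections \ref{s:trans} to \ref{s:fp}.}

\section{Translations at infinity}\label{s:trans}

The affine group does not act on a compact interval, so we begin by replacing $G$ with groups of maps of the line.

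\begin{dfn}
Let $L_-$ and $L_+$ be nonzero finitely generated subgroups of $A_0$. The group $N(L_-,L_+)$ consists of the elements of $G(\RR)$ that agree near $\pm\infty$ with a translation by an element of $L_\pm$. We denote by $\cN$ the family of all these groups. For $M\in\cN$, we write $M_{\le a}$ and $M_{\geq a}$ for the subgroups supported in $(-\infty,a]$ and $[a,\infty)$.
\end{dfn}

Fix $e>0$ in $A_0$ and put $N=N(e\ZZ,e\ZZ)$.

\begin{prp}\label{transfer}
Let $a<b$. The group $G[a,b]$ is of type $\FP_n$ if and only if $N$ is. In that case so are the groups in $\cN$ and all the groups $N_{\le c}$ and $N_{\geq c}$. The same is true for finite presentation.
\end{prp}

One direction comes from the next lemma.

\begin{lmm}\label{hnn}
Let $M=N(e_-\ZZ,e_+\ZZ)$ with $e_\pm>0$, and let $a<b$. In each of the chains $G[a,b]\le M_{\geq a}\le M$ and $G[a,b]\le M_{\le b}\le M$, every group is an ascending HNN extension of the previous one. Every group in $\cN$ has a normal subgroup of this form, with finitely generated abelian quotient.
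\end{lmm}

\begin{proof}
By (BS1), some $t\in M_{\geq a}$ equals $x+e_+$ for $x\geq b$. The groups $t^kG[a,b]t^{-k}=G[a,b+ke_+]$, $k\geq0$, exhaust the kernel of the map $M_{\geq a}\to e_+\ZZ$ given by the germ at $+\infty$. For the second step, use in the same way an element of $M$ equal to $x-e_-$ for $x\le a$. The other chain is symmetric, and the last claim is clear.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
By Lemma \ref{hnn}, it only remains to pass from $N$ to an arbitrary $G[a,b]$. We use a conjugating map of the kind found in \cite{BS}. Take $c\in A\cap(a,b)$ and $p\in P$ with $p<1$. The intervals $[h_{a,p}(c),c]$ and $[c,h_{b,p}(c)]$ have lengths in $A_0$, so a PL map $\varphi$ sends them onto $[-e,0]$ and $[0,e]$. Extend it to a homeomorphism $(a,b)\to\RR$ by
\[
\varphi(h_{a,p}(x))=\varphi(x)-e\quad(x\le c),\qquad \varphi(h_{b,p}(x))=\varphi(x)+e\quad(x\geq c).
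\]
Then $\varphi^{-1}N\varphi$ consists of the elements of $G[a,b]$ whose slopes at $a$ and $b$ are powers of $p$. This is a normal subgroup with finitely generated abelian quotient.
\end{proof}

\section{Straight complexes}

Let $\Delta$ be the simplicial complex whose simplices are all the nonempty finite subsets of $A$, oriented by the order. The group $\Gamma$ acts transitively on the vertices, with stabilizer $P$, and freely on the other simplices.

\begin{dfn}
A \emph{straight complex} is a nonempty $\Gamma$-invariant subcomplex $K\subseteq\Delta$ with finitely many orbits of simplices. We denote by $K_J$ the subcomplex of simplices contained in an interval $J$, abbreviated $K_{\le a}$ and $K_{\geq a}$ for half-lines. We denote by $K^\delta$ the subcomplex of simplices of diameter at most $\delta\in(0,\infty]$. The same notation applies to $\Delta$.
\end{dfn}

The straight complexes form a directed family with union $\Delta$. A system of abelian groups $X(K)$, functorial in $K$, is \emph{negligible} if for each $K$ there is $K'\supseteq K$ such that $X(K)\to X(K')$ is zero. If the system depends on parameters, \emph{uniformly} means that $K'$ does not depend on them. Subquotients and extensions of (uniformly) negligible systems are (uniformly) negligible. An \emph{essential isomorphism} is a natural map with negligible kernel and cokernel.

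\begin{prp}\label{straight}
\leavevmode
\begin{enumerate}
\item The inclusions $K^\delta_{\geq a}\subseteq K^\delta$, $K^\delta_{\le a}\subseteq K^\delta$ and $K_{[a,b]}\subseteq K^{b-a}$ induce essential isomorphisms on each $\tH_i$, uniformly in $a<b$ and $\delta$.
\item $\Gamma$ is of type $\FP_m$ if and only if $\tH_i(K)$ is negligible for $i<m$.
\item $\Gamma_{\le1}$ is of type $\FP_m$ if and only if $\tH_i(K_{[a,b]})$ is negligible for $i<m$, uniformly in $a<b$.
\end{enumerate}
\end{prp}

We write $\tC$ for the kernel of the augmentation of a chain complex $C$. Thus $\tC(\Delta)$ is a free $\ZZ\Gamma$-resolution of the augmentation ideal $\fa$ of the group ring $\ZZ A$, with $\fa$ placed in degree $0$. In this section and the next, resolutions of ideals are indexed in this way.

The complexes $\Delta^\delta$ and $\Delta^\delta_{\geq0}$ are acyclic. Indeed, any finite set of vertices can be enlarged until its consecutive gaps are at most $\delta$. In the subcomplex it then spans, the least vertex has a simplex as its link, and we can remove it and use induction.

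Let $R_+\subseteq\ZZ A$ be the ring spanned by the $\tau_a$ with $a\geq0$. Given a $P$-invariant multiplicative set $\cS\subseteq R_+\smallsetminus\{0\}$, put
\[
R=\cS^{-1}R_+,\qquad D(K^\delta)=\cS^{-1}\tC(K^\delta_{\geq0}),\qquad \fm=\ker(R\to\cS^{-1}\ZZ).
\]
Let $RP$ and $RP_{\le1}$ be the skew group and monoid rings. Each $D(\Delta^\delta)$ is exact and has $\fm$ in degree $0$. In positive degrees $D(\Delta)$ is free over $RP$, on representatives of the $P$-orbits of simplices with least vertex $0$. The next lemma is a comparison of filtered resolutions in the manner of \cite{BR}.

\begin{lmm}\label{compare}
The $RP_{\le1}$-module $R$ is of type $\FP_\infty$. If $m\geq1$ and the $RP_{\le1}$-module $\fm$ is of type $\FP_{m-1}$, then $H_i(D(K^\delta))$ is negligible for $i<m$, uniformly in $\delta$.
\end{lmm}

\begin{proof}
Choose a basis $t_1,\dots,t_d<1$ of $P$ and form the Koszul complex of the elements $t_j-1$ over $\ZZ P_{\le1}$. Since $t_1$ acts as the identity on its homology, that homology does not change when $t_1$ is inverted. The ring then becomes $\ZZ P$, so the complex is a resolution of $\ZZ$. As $R$ is torsion-free, $RP_{\le1}$ is a flat right $\ZZ P_{\le1}$-module, and inducing proves the first claim.

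Now let $\cF$ be a free $RP_{\le1}$-resolution of $\fm$, finitely generated in degrees $1,\dots,m$. Extending scalars in positive degrees gives an $RP$-resolution $\cF^\infty$ of $\fm$, which is the increasing union of the exact complexes $p\cF$, $p\in P$. The complexes $\cF^\delta=\bigcup_{p\le\delta}p\cF$ are exact, and $p\cF^\delta=\cF^{p\delta}$, just as $pD(\Delta^\delta)=D(\Delta^{p\delta})$.

By induction on the degree, define on basis elements $RP$-linear chain maps $\phi\colon D(\Delta)\to\cF^\infty$ and $\psi\colon\cF^\infty\to D(\Delta)$, both the identity on $\fm$, and a homotopy $\eta$ with $1-\psi\phi=\partial\eta+\eta\partial$ and $\eta(\fm)=0$. Exactness allows us to require
\[
\phi(\sigma)\in\cF^{\diam\sigma},\qquad\psi(\cF)\subseteq D(\Delta^1),\qquad\eta(\sigma)\in D(\Delta^{\diam\sigma}).
\]
Then all three maps respect the filtrations by $\delta$. Given $K$, choose $K'\supseteq K$ so that $D(K')$ contains $\psi(\cF^\infty)$ and $\eta(D(K))$ in degrees at most $m$. If $z$ is a cycle of $D(K^\delta)$ of degree $i<m$, then $\phi z=\partial w$ with $w\in\cF^\delta$, and $z=\partial(\psi w+\eta z)$ bounds in $D(K'^{\,\delta})$.
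\end{proof}

\begin{proof}[Proof of Proposition \ref{straight}]
(1) Let $\cS$ consist of the elements $1-x$ with $x$ in the span of the $\tau_a$, $a>0$. Then $\cS^{-1}\ZZ=0$, so $\fm=R$ and Lemma \ref{compare} applies in every degree. Given $i$ and $K$, we obtain $K'$ with the following property. For each reduced $i$-cycle $z$ of $K^\delta_{\geq0}$ there is $1-x\in\cS$ such that $z$ is homologous to $xz$, and hence to every $x^kz$, in $K'^{\,\delta}_{\geq0}$. By translation, the same $K'$ works for every half-line $[a,\infty)$.

For large $k$, the element $x^k$ involves only large translations. So every reduced $i$-cycle of $K^\delta$ is homologous in $K'^{\,\delta}$ to cycles lying arbitrarily far to the right. Moreover, if $z$ lies in $K^\delta_{\geq a}$ and $z=\partial w$ in $K^\delta$, then $x^kw$ lies in $K^\delta_{\geq a}$ for large $k$, so $z$ bounds in $K'^{\,\delta}_{\geq a}$. This settles the first inclusion, and the second is symmetric.

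For $\delta=b-a$, the subcomplexes $K^\delta_{\le b}$ and $K^\delta_{\geq a}$ cover $K^\delta$ and meet in $K_{[a,b]}$. Hence $H_i(K^\delta_{\le b},K_{[a,b]})\cong H_i(K^\delta,K^\delta_{\geq a})$ is uniformly negligible for each $i$, and the third inclusion follows.

(2) This is Brown's criterion \cite[Theorem 2.2]{brown}, since $\Delta$ is contractible and all stabilizers are of type $\FP_\infty$.

(3) We may assume $m\geq1$. Now let $\cS=\{\tau_a: a\geq0\}$. Then $RP_{\le1}=\ZZ\Gamma_{\le1}$, $\fm=\fa$ and $D(K^\delta)=\tC(K^\delta)$. Since $R=\ZZ A$ is of type $\FP_\infty$, the monoid $\Gamma_{\le1}$ is of type $\FP_m$ if and only if the module $\fa$ is of type $\FP_{m-1}$. So Lemma \ref{compare} and (1) give one implication.

For the converse, fix $\lambda>1$ in $P$. Assign to each simplex $\sigma$ of dimension $k\geq1$ a \emph{size} in $P\cap[\lambda^k\diam\sigma,\lambda^{k+1}\diam\sigma)$, in such a way that an affine map multiplies sizes by its slope. Faces have smaller size. For $q\in P$, the simplices of $K$ of size at most $q$ therefore span a complex $E(K,q)$ of finitely generated free $\ZZ\Gamma_{\le1}$-modules, in positive degrees. These complexes exhaust $C_{\geq1}(\Delta)$, which is thus a flat resolution of $\fa$, and
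\[
\Tor_{i-1}\Big(\prod\ZZ\Gamma_{\le1},\fa\Big)=\varinjlim_{K,q}\prod H_i(E(K,q)).
\]
Apply the hypothesis and (1) to $K^\delta$, for some $\delta\geq q$ in $A$. We find $K'$ and $q'$ such that $E_1(K',q')$ maps onto $\fa$, and such that, for $1\le i<m$, every $i$-cycle of $\Delta$ lying in $E(K,q)$ bounds in $E(K',q')$. So the limit above maps onto $\prod\Tor_{i-1}(\ZZ\Gamma_{\le1},\fa)$ for all $i$, and injectively for $i<m$. By (BE2), $\fa$ is of type $\FP_{m-1}$.
\end{proof}

We close the section by restating condition (d).

\begin{lmm}\label{condd}
Suppose that $\Gamma$ is of type $\FP_n$. If one of the groups $(\ext^{n+1}A)_P$, $H_n(\Gamma;\fa)$ and $H_n(\Gamma_0;\fa)$ is finitely generated, so are the other two.
\end{lmm}

\begin{proof}
We work modulo finitely generated abelian groups. Both $\Gamma$ and $\Gamma_0$ act on $A$ with finitely many orbits and stabilizers isomorphic to $P$. So the last two groups may be replaced by $H_{n+1}(\Gamma)$ and $H_{n+1}(\Gamma_0)$.

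Both $\Gamma$ and $\Gamma_0$ are of type $\FP_n$, and $\ZZ P$ is Noetherian. Hence $H_q(A)=\ext^qA$ and $H_q(A_0)=\ext^qA_0$ are finitely generated $\ZZ P$-modules for $q\le n$. The homology of $P$ with coefficients in such a module is finitely generated. The Lyndon--Hochschild--Serre spectral sequence therefore replaces our two groups by $(\ext^{n+1}A)_P$ and $(\ext^{n+1}A_0)_P$.

Finally, the cokernel of the injection $\ext^{n+1}A_0\to\ext^{n+1}A$ is filtered by quotients of the modules $\ext^qA_0\otimes(A/A_0)^{\otimes(n+1-q)}$, $q\le n$. It is thus a finitely generated $\ZZ P$-module, and the claim follows.
\end{proof}

\section{Bent complexes}

The group $N$ does not act on a straight complex, so we add all the PL images of its simplices. For ordinary homology, the idea of studying PL groups through the affine group goes back to Greenberg \cite{greenberg}; see also \cite{stein}. We write $|\sigma|=[\min\sigma,\max\sigma]$.

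\begin{dfn}
The \emph{bent complex} $\hK$ has a $k$-simplex for each pair $(\sigma,f)$, where $\sigma$ is a $k$-simplex of $K$ and $f\colon|\sigma|\to\RR$ is a PL map. We identify $(\gamma\sigma,f)$ with $(\sigma,f\gamma)$ for $\gamma\in\Gamma$. Faces are given by restriction. The \emph{hull} of $(\sigma,f)$ is the interval $f(|\sigma|)$, and $\hK_J$ consists of the simplices with hull in $J$. We define $\hD$ in the same way.
\end{dfn}

This is a semi-simplicial complex with vertex set $A$, and it contains $K$. The group $G(\RR)$ acts on it by composition, and the stabilizer of a simplex consists of the elements that are the identity on its hull.

\begin{prp}\label{bent}
If conditions \textup{(b)}, \textup{(c)} and \textup{(d)} hold, then $\tH_i(\hK)$ is negligible for $i\le n$.
\end{prp}

We first see how $\hK$ is assembled from pieces of $K$.

\begin{lmm}\label{ss}
There is a spectral sequence $E^1_{pq}\Rightarrow\tH_{p+q}(\hK)$, natural in $K$, in which $E^1_{pq}$ is a direct sum of groups $\tH_q(K_J)$ over a family of intervals $J$ independent of $K$. For $p=0$ all the intervals equal $\RR$, and the edge map is induced by embeddings $K\to gK\subseteq\hK$ with $g\in G(\RR)$. For $p=1$ all the intervals are half-lines. Moreover, $\hD_J$ is acyclic for every closed interval $J$.
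\end{lmm}

\begin{proof}
The \emph{jump} of a PL map at a point is its right slope divided by its left slope. For each finitely supported function $j\colon A\to P$, choose $f_j\in G(\RR)$ with jumps $j$. A simplex $(\sigma,f)$ of $\hK$ lies in $f_j^{-1}K$ exactly when $j$ agrees with the jumps of $f^{-1}$ in the interior of the hull.

Take any tree with vertex set $P$, based at $1$, and let $\mathbf T$ be the restricted product of copies of it indexed by $A$. This is a contractible cube complex whose vertices are the functions $j$. For a cube $c$, let $Y_c$ be the intersection of the $f_j^{-1}K$ over the corners $j$ of $c$. The cubes for which $Y_c$ contains a given simplex form a contractible subcomplex of $\mathbf T$, obtained by prescribing the coordinates in the interior of its hull. Hence the double complex $\bigoplus_c\tC(Y_c)$ computes $\tH_*(\hK)$, and gives a spectral sequence with $E^1_{pq}=\bigoplus_{\dim c=p}\tH_q(Y_c)$.

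Let $j$ be a corner of $c$, and let $s_1<\dots<s_p$ be the images under $f_j$ of the $p$ coordinates that vary along $c$. Then $f_jY_c$ consists of the simplices of $K$ whose hull has no $s_i$ in its interior, that is,
\[
f_jY_c=K_{\le s_1}\vee K_{[s_1,s_2]}\vee\dots\vee K_{\geq s_p}.
\]
This gives the description of $E^1$. For the last claim, repeat the argument with $\Delta$, keeping only the simplices with hull in $J$. Each $Y_c$ is then a wedge of full simplices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bent}]
Let $p+q\le n$ and $(p,q)\neq(0,n)$. Then $q\le n-1$, and compact intervals can occur in $E^1_{pq}$ only if $q\le n-2$. So $E^1_{pq}$ is negligible by Proposition \ref{straight}. It remains to find, for each $K$, a complex $K'$ such that $H_n(K)\to H_n(\hK')$ is zero, because the same then holds for every $gK$.

Let $\cF$ be a free $\ZZ\Gamma$-resolution of $\fa$, finitely generated in degrees $1,\dots,n$, and put $Z=\ker(\cF_n\to\cF_{n-1})$. The kernel of $Z_{\Gamma_0}\to(\cF_n)_{\Gamma_0}$ is $H_n(\Gamma_0;\fa)$, so $Z_{\Gamma_0}$ is finitely generated by Lemma \ref{condd}. Choose equivariant chain maps $\phi\colon\tC(\Delta)\to\cF$ and $\psi\colon\cF\to\tC(\Delta)$ extending the identity of $\fa$, and an equivariant homotopy $\eta$ between $\psi\phi$ and the identity. Choose $K_1\supseteq K$ carrying $\psi(\cF_n)$ and $\eta(C_n(K))$. The image of $H_n(K)$ in $H_n(K_1)$ then lies in the image of the $\Gamma$-map $\psi\colon Z\to H_n(K_1)$.

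By Proposition \ref{straight}(1), there is $K_2\supseteq K_1$ such that, for every $a$, every $n$-cycle $z$ of $K_1$ is homologous in $K_2$ to a cycle $z_-$ in $(-\infty,a]$ and to a cycle $z_+$ in $[a,\infty)$. In $H_n(\hK_2)$ we have
\[
[h_{a,p}z]=[h_{a,p}z_+]=r_{a,p}[z_+]=r_{a,p}[z_-]=[z_-]=[z].
\]
Therefore $Z\to H_n(\hK_2)$ factors through $Z_{\Gamma_0}$. Its image is a finitely generated abelian group, which dies in some $H_n(\hK')$ because $\hD$ is acyclic.
\end{proof}

\section{Homological finiteness}

We now connect the bent complexes with the group, in both directions.

\begin{prp}\label{step}
Suppose that $\tH_i(\hK)$ is negligible for $i\le n$. If $n=1$, the abelianization of $N$ is finitely generated. If $n\geq2$ and $N$ is of type $\FP_{n-1}$, then $N$ is of type $\FP_n$.
\end{prp}

\begin{prp}\label{necessary}
If $G$ is of type $\FP_n$, $n\geq1$, then conditions \textup{(b)}, \textup{(c)} and \textup{(d)} hold.
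\end{prp}

Brown's criterion does not give Proposition \ref{step}, since the vertex stabilizers $N_{\le a}\times N_{\geq a}$ are no simpler than $N$. We will use their product structure instead. For a group $X$ and a null system $Q=(Q_\alpha)$ of $X$-modules, write $T^i(X)=T^i(X;Q)=\varinjlim H^i(X;Q_\alpha)$. Note that $T^0$ is always zero.

\begin{lmm}\label{product}
Let $Q$ be a null system of $(X\times Y)$-modules. Suppose that $n\geq2$ and $X,Y$ are of type $\FP_{n-1}$, or that $n=1$ and the action on $Q$ is trivial. Then a class in $T^n(X\times Y)$ is determined by its restrictions to $X$ and $Y$. For each such class $c$, there is a class with restrictions $c|_X$ and $0$.
\end{lmm}

\begin{proof}
For $n=1$ the classes are homomorphisms, and this is clear. Let $n\geq2$. The systems $H^q(Y;Q_\alpha)$ are null for $q<n$ by (BE1). So in the limit of the Lyndon--Hochschild--Serre spectral sequences all the terms with $p,q<n$ vanish, and
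\[
T^n(X;Q^Y)\xrightarrow{\ \mathrm{inf}\ }T^n(X\times Y;Q)\xrightarrow{\ \mathrm{res}\ }T^n(Y;Q)
\]
is exact. The functor $T^n(X;-)$ is left exact on null systems, since $T^{n-1}(X;-)$ vanishes on them. In particular $T^n(X;Q^Y)\to T^n(X;Q)$ is injective, which proves the first claim.

If $y_1,\dots,y_r$ generate $Y$, then $Q^Y$ is the kernel of $(y_i-1)_i\colon Q\to Q^r$. The class $c|_X$ is fixed by each $y_i$, so by left exactness it comes from $T^n(X;Q^Y)$. Inflating gives the required class.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $Q$ be a null system of $N$-modules, with trivial action if $n=1$. We show that $T^n(N)=0$. For $n\geq2$ this suffices by (BE1). For $n=1$, take as $Q$ the quotients of the abelianization by its finitely generated subgroups.

By Proposition \ref{transfer}, the functors $T^q$ with $q<n$ vanish on $N_{\le a}$, on $N_{\geq b}$ and on their products. The Mayer--Vietoris sequences of the HNN extensions in Lemma \ref{hnn} then show that
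\begin{equation}\label{detect}
T^n(N)\to T^n(N_{\le a})\quad\text{and}\quad T^n(N)\to T^n(N_{\geq a})\quad\text{are injective.}
\end{equation}

Let $c\in T^n(N)$. By Lemma \ref{product}, for each $a\in A$ there is a unique class $c_a\in T^n(N_{\le a}\times N_{\geq a})$ which agrees with $c$ on $N_{\le a}$ and is zero on $N_{\geq a}$. By uniqueness the family $(c_a)$ is $N$-equivariant, and for $a<b$ the classes $c_a$ and $c_b$ agree on $N_{\le a}\times N_{\geq b}$.

By (BS1) and (a), the group $N$ has finitely many orbits of simplices in $\hK$. A simplex with hull $[a,b]$ has stabilizer $N_{\le a}\times N_{\geq b}$. Put $T^n_N(\hK)=\varinjlim H^n_N(\hK;Q_\alpha)$, using equivariant cohomology. The spectral sequence of the action converges to this group, and its term $E_1^{pq}$ is a finite sum of groups $T^q$ of stabilizers of $p$-simplices. The rows $q<n$ vanish, so
\[
T^n_N(\hK)=\ker\big(E_1^{0,n}\to E_1^{1,n}\big).
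\]
The family $(c_a)$ lies in this kernel. It defines classes $c_K\in T^n_N(\hK)$, compatible with restriction in $K$.

Now consider the exact sequence
\[
H^n(N;Q_\alpha)\to H^n_N(\hK;Q_\alpha)\to\Ext^n_{\ZZ N}(\tC(\hK),Q_\alpha).
\]
The last group has a natural filtration by subquotients of $\Ext^{n-q}_{\ZZ N}(\tH_q(\hK),Q_\alpha)$, $0\le q\le n$. Choose $K_0\subseteq\dots\subseteq K_{n+1}$ so that each inclusion of bent complexes is zero on $\tH_q$ for $q\le n$. Restriction from $K_{n+1}$ to $K_0$ is then zero on the last group. Since $c_{K_0}$ is the restriction of $c_{K_{n+1}}$, it comes from a class $c'\in T^n(N)$.

The class $c'$ restricts to $c_a$ on the stabilizer of $a$. It is zero on $N_{\geq a}$, so $c'=0$ by \eqref{detect}. It agrees with $c$ on $N_{\le a}$, so $c=0$, again by \eqref{detect}.
\end{proof}

For the other direction, let $\cE$ be the category whose objects are the intervals $[a,b]$ with $a\le b$, and whose morphisms are the PL maps of one interval into another. An $\cE$-module is a covariant functor from $\cE$ to abelian groups, and the free modules are the sums of functors $\ZZ\cE(J,-)$. We write $\ZZ$ for the constant functor.

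\begin{lmm}\label{category}
If $G$ is of type $\FP_n$, then the $\cE$-module $\ZZ$ is of type $\FP_{n+1}$.
\end{lmm}

\begin{proof}
The modules $J\mapsto C_k(\Delta_J)$ form a resolution of $\ZZ$. For $k=0$ we get the free module $\ZZ\cE(\{0\},-)$. For $k\geq1$, by (BS1) and (a), we get a finite sum of modules $\ZZ\cE(|\sigma|,-)\otimes_{G_\sigma}\ZZ$, where $\sigma=\{a_0<\dots<a_k\}$ and $G_\sigma=\prod G[a_{i-1},a_i]$. The group $G_\sigma$ is of type $\FP_n$ by Proposition \ref{transfer}, and it acts freely on each set $\cE(|\sigma|,J)$. So these modules are of type $\FP_n$. The term of degree $k$ is therefore of type $\FP_{n+1-k}$ for every $k\le n+1$, and dimension shifting gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{necessary}]
Regard $C(\hK)$ as the complex of $\cE$-modules $J\mapsto C(\hK_J)$. It is free, with one generator for each $\Gamma$-orbit of simplices of $K$. By Lemma \ref{ss}, $C(\hD)$ is a free resolution of $\ZZ$. By Lemma \ref{category}, it is homotopy equivalent to a free complex that is finitely generated in degrees at most $n+1$. So there are a straight complex $K_0$, a chain map $\rho$ of $C(\hD)$ with image in $C(\hK_0)$ in those degrees, and a homotopy $\eta$ with $1-\rho=\partial\eta+\eta\partial$. Given $K$, choose $K'\supseteq K\cup K_0$ with $\eta(C(\hK))\subseteq C(\hK')$.

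For a contravariant functor $V$ on $\cE$, consider the complex
\[
V\otimes_\cE C(\hK)=\Big(\bigoplus_{\sigma\in K}V(|\sigma|)\Big)_\Gamma .
\]
If one of its cycles $z$, of degree at most $n$, equals $\partial w$ in $V\otimes_\cE C(\hD)$, then $z=\partial(\rho w+\eta z)$ already bounds in $V\otimes_\cE C(\hK')$. Here $K'$ does not depend on $V$.

Fix $a\le b$. Let $V([x,y])$ be the free abelian group on the pairs $(\gamma,\gamma')\in\Gamma^2$ with $x<\gamma(a)\le y$ and $x\le\gamma'(b)<y$. A morphism $f\colon J\to J'$ sends a pair in $V(J')$ to $0$ unless the pair lies in $V(f(J))$. In that case it composes $\gamma$ with the left germ of $f^{-1}$ at $\gamma(a)$, and $\gamma'$ with the right germ of $f^{-1}$ at $\gamma'(b)$.

For this $V$, the complex above splits according to the value of $\gamma^{-1}\gamma'$. The summand with $\gamma=\gamma'$ has as a basis the simplices $\sigma\in K$ with $\min\sigma<a$ and $\max\sigma>b$. It is the chain complex of the pair $(K,K_{\le b}\cup K_{\geq a})$, and it is exact when $K$ is replaced by $\Delta$. We conclude that
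\begin{equation}\label{pairs}
H_i(K,K_{\le b}\cup K_{\geq a})\text{ is negligible for }i\le n,\text{ uniformly in }a\le b.
\end{equation}

Take $a=b$. Then $\tH_i(K_{\le a})\oplus\tH_i(K_{\geq a})\to\tH_i(K)$ has negligible kernel for $i<n$. By Proposition \ref{straight}(1), each of the two summands maps by an essential isomorphism. This forces $\tH_i(K)$ to be negligible for $i<n$, which is (b).

Now \eqref{pairs} shows that $\tH_i(K_{\le b}\cup K_{\geq a})$ is uniformly negligible for $i<n$, as are $\tH_i(K_{\le b})$ and $\tH_i(K_{\geq a})$. By Mayer--Vietoris, $\tH_i(K_{[a,b]})$ is uniformly negligible for $i<n-1$, which is (c).

Finally, take $V=\ZZ$. The group $H_n(\Gamma;\fa)=H_{n+1}(C(\Delta)_\Gamma)=\Tor^\cE_{n+1}(\ZZ,\ZZ)$ is finitely generated by Lemma \ref{category}, and Lemma \ref{condd} gives (d).
\end{proof}

\section{Finite generation}\label{s:fg}

To start the induction in Proposition \ref{step}, we must pass from the abelianization to the group.

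\begin{prp}\label{fg}
If the abelianization of $N$ is finitely generated, then so is $N$.
\end{prp}

By (BS1), the class of $g(a)-a$ in $A/A_0$ does not depend on $a\in A$, and it defines a homomorphism on $G(\RR)$. Let $W$ be its kernel. The group $G(\RR)$ is generated by $\Gamma$ and the maps $r_{0,p}$, so it is finitely generated, and so is its finite-index subgroup $W$.

Let $B\le W$ be the subgroup of elements with bounded support, and let $U\le W$ be the subgroup of elements that are the identity on $[0,\ell]$. Then $U$ commutes with $G$. By (BS1), every pair of germs in $\Gamma_0\times\Gamma_0$ occurs at $\pm\infty$ for some element of $U$. This has the following consequences.

\begin{rmk}\label{family}
We have $W=BU$ and $W/B\cong\Gamma_0\times\Gamma_0$. The family $\cN$ is directed and invariant under conjugation by $W$. Each inclusion in $\cN$ is a composite of \emph{elementary} ones, of the form $M\trianglelefteq M\langle t\rangle$ with $t\in U$.
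\end{rmk}

\begin{lmm}\label{normal}
Some finitely generated subgroup of $N$ contains a nontrivial normal subgroup of $W$.
\end{lmm}

\begin{proof}
By Lemma \ref{hnn}, each $M\in\cN$ is generated by $G$ and a finite set $X_M$. For a finite subset $\alpha\subseteq G$, put $M_\alpha=\langle\alpha,X_M\rangle$. These groups exhaust $M$, and two choices of $X_M$ give the same $M_\alpha$ for all large $\alpha$.

Let $M\le M'=M\langle t\rangle$ be an elementary inclusion, and take $X_{M'}=X_M\cup\{t\}$. For large $\alpha$, the group $M_\alpha$ contains $tX_Mt^{-1}$, $t^{-1}X_Mt$ and the cyclic group $\langle t\rangle\cap M$. Since $t$ commutes with $\alpha$, it normalizes $M_\alpha$, and hence $M'_\alpha\cap M=M_\alpha$. By Remark \ref{family}, for each $M\in\cN$ the group $M_\alpha\cap B$ equals $B_\alpha=N_\alpha\cap B$ for large $\alpha$.

If $u\in U$, then $uN_\alpha u^{-1}=(uNu^{-1})_\alpha$ for large $\alpha$, so $u$ normalizes $B_\alpha$ for large $\alpha$. An element of $B$ lies in $B_\alpha$ for large $\alpha$. As $W=BU$ is finitely generated, $B_\alpha$ is normal in $W$ for large $\alpha$.
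\end{proof}

\begin{proof}[Proof of Proposition \ref{fg}]
We use Higman's commutator trick \cite{higman}. Take $g\neq1$ in the normal subgroup of Lemma \ref{normal}, and an interval $J$ of positive length disjoint from $g(J)$. If $x$ and $y$ are supported in $J$, then $[x,y]=[[x,g],y]$ lies in that subgroup. Any two elements of $B$ can be conjugated into $G(J)$ by the same homothety. So the derived group $B'$ lies in a finitely generated subgroup of $N$.

By (BS1), an element of $N$ agrees on any compact interval with an element of $B$. Hence $B/B'$ is central in $N/B'$, and $N/B'$ is nilpotent. A nilpotent group with finitely generated abelianization is finitely generated, and the result follows.
\end{proof}

The first half of Theorem \ref{main} is now proved. The conditions are necessary by (BS2) and Proposition \ref{necessary}. If they hold, Propositions \ref{bent}, \ref{step} and \ref{fg} show in turn that $N$ is of type $\FP_1,\dots,\FP_n$, and Proposition \ref{transfer} carries this to $G$.

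\section{Finite presentation}\label{s:fp}

For the second half of the theorem we may assume that $G$ is of type $\FP_2$, and we do so throughout this section. Then $\Gamma$ is of type $\FP_2$. A metabelian group of type $\FP_2$ is finitely presented \cite[Theorem 5.4]{BS80}, so $\Gamma$ and $\Gamma_0$ are finitely presented. Two statements remain to be proved.

\begin{prp}\label{line}
The group $G(\RR)$ is finitely presented if and only if \textup{(e)} holds.
\end{prp}

\begin{prp}\label{fp}
The group $N$ is finitely presented if and only if $G(\RR)$ is.
\end{prp}

Let $E=\Gamma*_P(P\times P)$, where $P\times P$ is the group of the maps $l_{0,p}r_{0,q}$ and its diagonal is identified with the homotheties $h_{0,p}$. This is a finitely presented group. In $E$, define $l_{a,p}$ and $r_{a,p}$ by conjugating with $\tau_a$. For $s>0$ in $A$, let $\Rel(s)$ be the relations
\[
[l_{0,p},r_{s,q}]=1\qquad(p,q\in P),
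\]
which amount to finitely many. The next lemma is a form of the presentation of Brin and Squier \cite{BrSq}; see also \cite[Chapter D]{BS}.

\begin{lmm}\label{pres}
The group $G(\RR)$ is the quotient of $E$ by all the relations $\Rel(s)$.
\end{lmm}

\begin{proof}
In the quotient we have $r_{a,p}r_{b,q}r_{a,p}^{-1}=r_{h_{a,p}(b),q}$ for $a\le b$. So every element can be written as $\gamma r_{a_1,p_1}\cdots r_{a_k,p_k}$, with $\gamma\in\Gamma$, $a_1<\dots<a_k$ and all $p_i\neq1$. If $k\geq1$, the corresponding map has a break at $a_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{line}]
Suppose that $G(\RR)$ is finitely presented. Then finitely many relations $\Rel(s_i)$ suffice in Lemma \ref{pres}. Let $S$ be the additive monoid generated by the $P$-orbits of the $s_i$. We make $E$ act on the set $\Gamma$. The subgroup $\Gamma$ acts by left multiplication, and
\[
l_{0,p}r_{0,q}\cdot\gamma=\begin{cases}h_{0,q}\gamma&\text{if }\gamma(0)\in S,\\ h_{0,p}\gamma&\text{if }\gamma(0)\notin S.\end{cases}
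\]
This is an action because $S$ is $P$-invariant. The element $l_{0,p}$ moves $\gamma$ only if $\gamma(0)\notin S$, and $r_{s,q}$ moves it only if $\gamma(0)\in s+S$. So the relations $\Rel(s_i)$ hold in this action, and therefore all the $\Rel(s)$ do.

If some $s>0$ in $A$ were not in $S$, we would have
\[
l_{0,p}r_{s,q}\cdot\tau_s=h_{0,p}h_{s,q}\tau_s,\qquad r_{s,q}l_{0,p}\cdot\tau_s\in\{h_{0,p}\tau_s,\ h_{s,q}h_{0,p}\tau_s\}.
\]
These differ when $p,q\neq1$. Hence (e) holds.

Conversely, suppose that the orbits of $a_1,\dots,a_r$ generate $A\cap(0,\infty)$. Since $A/A_0$ is finite, the determinant trick gives an element of $\ZZ P$ with nonzero augmentation that annihilates $A$. Separating its positive and negative terms, we get an equality of real numbers
\begin{equation}\label{shorten}
p_1+\dots+p_k=q_1+\dots+q_{k'},\qquad p_i,q_j\in P,\quad k>k'\geq1.
\end{equation}
Impose on $E$ the relations $\Rel(s)$ for the finitely many nonzero $s=\sum m_ia_i$ with $0\le m_i<k$. Let $\Omega$ be the set of all $s$ for which $\Rel(s)$ then holds. It is $P$-invariant.

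If $s$, $t$ and $s+t$ lie in $\Omega$, then so does $s+ut$ for every $u\in P$. Indeed, $r_{s,u}=h_{s,u}l_{s,u}^{-1}$ commutes with $l_{0,p}$ by $\Rel(s)$, and conjugates $r_{s+t,q}$ to $r_{s+ut,q}$ by $\Rel(t)$. So it conjugates $\Rel(s+t)$ to $\Rel(s+ut)$.

We show by induction on $m$ that $\Omega$ contains all sums $u_1a_{i_1}+\dots+u_ma_{i_m}$ with $u_j\in P$. The case $m=1$ is clear. If $\Omega$ contains all shorter sums, the previous paragraph shows that membership in $\Omega$ does not depend on the coefficients $u_j$. If some $a_i$ occurs at least $k$ times, choose the coefficients so that \eqref{shorten} shortens the sum. Otherwise take them all equal to $1$. Thus all the $\Rel(s)$ hold, and $G(\RR)$ is finitely presented.
\end{proof}

For Proposition \ref{fp} we repeat the argument of Lemma \ref{normal}, with relations in place of generators. Fix a presentation of $G$ with finitely many generators and a sequence of relators. By Lemma \ref{hnn}, it extends to a presentation of any $M\in\cN$ by adding finitely many generators and relators. Let $M_k$ be the finitely presented group obtained from this by keeping only the first $k$ relators of $G$, together with all the added ones. Let $B_k(M)\le M_k$ be the preimage of $B$.

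A homomorphism $M\to M'$ that is the identity on $G$ lifts, for all large $k$, to a homomorphism $M_k\to M'_k$ fixing the generators of $G$. To see this, choose words for the images of the added generators. Only the finitely many added relators have to be checked. Two choices of words give the same lift for large $k$. In particular, for large $k$, lifts respect composition and isomorphisms lift to isomorphisms.

\begin{lmm}\label{same}
If $M\le M'$ in $\cN$, the lift of the inclusion maps $B_k(M)$ isomorphically onto $B_k(M')$ for large $k$.
\end{lmm}

\begin{proof}
We may assume that $M'=M\langle t\rangle$ is elementary, and we may choose its presentation. Conjugation by $t$ is an automorphism $\theta$ of $M$ that fixes $G$ pointwise. Present $M'$ by adding to $M$ the generator $t$, the relations $txt^{-1}=\theta(x)$ for the generators $x$ of $M$, and a relation $t^m=w$ if $M'/M$ has finite order $m$.

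For large $k$, the lift $\theta_k$ is an automorphism of $M_k$. In the finite case, for large $k$, it also fixes $w$ and its $m$-th power is conjugation by $w$, as these are finitely many conditions that hold in $M$. So $M'_k$ is an extension of $M_k$ with quotient $M'/M$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fp}]
We may replace $G(\RR)$ by its finite-index subgroup $W$. Suppose that $W$ is finitely presented. Put $B_k=B_k(N)$ and
\[
\mathcal A=\prod_k\Aut(B_k)\Big/\bigoplus_k\Aut(B_k).
\]
For $u\in U$, choose $M\in\cN$ containing $N$ and $uNu^{-1}$. By Lemma \ref{same}, both conjugation by $u$ and the inclusion lift to isomorphisms $B_k\to B_k(M)$ for large $k$. The first, followed by the inverse of the second, defines an element $\mu(u)\in\mathcal A$. Since lifts respect composition, $\mu(u)$ does not depend on $M$ and $\mu$ is a homomorphism.

For $b\in B$, conjugation by a word representing $b$ defines an element $\nu(b)\in\mathcal A$, and $\nu$ is a homomorphism with $\mu(u)\nu(b)\mu(u)^{-1}=\nu(ubu^{-1})$. If $b\in B\cap U$, that word commutes in $N_k$ with the generators of $G$ for large $k$, so $\mu(b)=\nu(b)$. Therefore $\mu$ and $\nu$ combine into a homomorphism $W=BU\to\mathcal A$.

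As $W$ is finitely presented, for large $k$ this comes from a homomorphism $W\to\Aut(B_k)$, under which each generator of $G$ acts as conjugation by the corresponding generator of $N_k$. Fix such a $k$. Every relator of $G$ then acts trivially on $B_k$, so it lies in the center of $B_k$. These relators normally generate the kernel of $N_k\to N$, which is therefore abelian. Since $N$ is of type $\FP_2$, its relation module is finitely generated, and so this kernel is a finitely generated $\ZZ N$-module. Hence $N$ is finitely presented.

Conversely, suppose that $N$ is finitely presented. Let $g_1,\dots,g_r$ generate $W$, and write $W$ as the limit of finitely presented groups $W_k$ on these generators. Choose $M\in\cN$ containing $N$ and all the $g_iNg_i^{-1}$. It is finitely presented by Proposition \ref{transfer}. So for large $k$ the inclusion lifts to $s\colon M\to W_k$, with $g_is(x)g_i^{-1}=s(g_ixg_i^{-1})$ for all $x\in N$. Then $s(B)$ is normal in $W_k$ and maps isomorphically onto $B$. Since $W/B\cong\Gamma_0\times\Gamma_0$ is finitely presented, the map $W_k/s(B)\to W/B$ becomes an isomorphism when $k$ is increased. For that $k$ we have $W_k=W$.
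\end{proof}

Together with Proposition \ref{transfer}, these two propositions complete the proof of Theorem \ref{main}.

\section{Cyclic and rational slopes}

In this section $P$ is finitely generated and $A$ is the subring of $\RR$ that it generates. So $\Gamma$ is finitely generated. Both corollaries use the following fact.

\begin{lmm}\label{small}
If $\Gamma_{\le1}$ is of type $\FP_1$, then $A$ is the ring generated by $P_{\le1}$.
\end{lmm}

\begin{proof}
The kernel $\fa$ of $\ZZ A\to\ZZ$ is finitely generated over $\ZZ\Gamma_{\le1}$, so $A\cong\fa/\fa^2$ is finitely generated over $\ZZ P_{\le1}$. Hence $pA$ lies in the ring generated by $P_{\le1}$ for some small $p\in P$, and $pA=A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cyclic}]
If $\lambda$ is transcendental, then $A/A_0\cong\ZZ$ and $F(\lambda)$ is not finitely generated. Assume that $\lambda$ is algebraic, with primitive minimal polynomial $f$. Then $A/A_0\cong\ZZ/f(1)$ is finite.

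(2) If $F(\lambda)$ is of type $\FP_2$, Lemma \ref{small} gives $\lambda\in\ZZ[\lambda^{-1}]$, so $\lambda$ is an algebraic integer. Conversely, if it is one, $L=\ZZ[\lambda]$ is a finitely generated group of translations. The cosets in $\Gamma_{\le1}/L$ are the pairs $(k,a+\lambda^{-k}L)$ with $k\geq0$. Joining each to $(k+1,a+\lambda^{-k-1}L)$ gives a tree, because $A$ is the increasing union of the $\lambda^{-k}L$. So there is an exact sequence
\[
0\to\ZZ[\Gamma_{\le1}/L]\to\ZZ[\Gamma_{\le1}/L]\to\ZZ\to0 .
\]
The module $\ZZ[\Gamma_{\le1}/L]$ is induced from $L$, so it is of type $\FP_\infty$, and hence so is $\Gamma_{\le1}$. Allowing all $k\in\ZZ$, the same holds for $\Gamma$. By Lemma \ref{condd}, (d) holds for every $n$ as well.

(1) We must decide when $(\ext^2A)_P$ is finitely generated. The eigenvalues of $\lambda$ on $\ext^2A\otimes\QQ$ are products of two conjugates of $\lambda$. If $\lambda^{-1}$ is not a conjugate, none of them is $1$. Then $\lambda-1\in\ZZ P$ acts injectively on $\ext^2A$, a torsion-free group of finite rank, and so its cokernel is finite.

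If $\lambda^{-1}$ is a conjugate, let $x\mapsto\bar x$ be the automorphism of $A$ that inverts $\lambda$. The map $x\wedge y\mapsto x\bar y-\bar xy$ is $P$-invariant, and its image contains $(\lambda-\lambda^{-1})\ZZ[\lambda+\lambda^{-1}]$. This group is finitely generated only if $\lambda+\lambda^{-1}$, and hence $\lambda$, is an algebraic integer. That case is covered by (2).

(3) By (2), it suffices to decide (e) for an algebraic integer $\lambda$. Suppose that the orbits of $a_1,\dots,a_r$ generate $A\cap(0,\infty)$, and let $x\mapsto x'$ be an embedding of $\QQ(\lambda)$ in $\mathbb C$ with $|\lambda'|\geq\lambda$. A positive $s\in A$ smaller than all the $a_i$ is a sum of terms $\lambda^ka_i$ with $k\le0$. Therefore $|s'|\le s\max_i(|a_i'|/a_i)$. The additive map $x\mapsto x'$ is then continuous on the dense subgroup $A$, so it is $\RR$-linear, and it fixes $1$. Hence $\lambda'=\lambda$, and $\lambda$ is a Perron number.

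For the converse we use a cone, as in Lind's work on Perron numbers \cite{lind}. In $L\otimes\RR$, let $\pi$ be the linear form extending the inclusion $L\subseteq\RR$, and let $v$ be the eigenvector of multiplication by $\lambda$ with eigenvalue $\lambda$ and $\pi(v)=1$. Take a rational polyhedral cone with $v$ in its interior, on which $\pi$ is positive away from $0$. By Gordan's lemma, its points in $L$ form a finitely generated monoid. For $s>0$ in $A$, the element $\lambda^ks$ lies in $L$ for large $k$, and its direction tends to that of $v$. So it lies in the cone for large $k$, and (e) holds.
\end{proof}

\begin{rmk}
For $\lambda=(7+\sqrt{13})/6$, a root of $3x^2-7x+3$, the three conditions in (BS2) hold and $F(\lambda)$ is not finitely generated. The obstruction is an analogue of the Sah--Arnoux--Fathi invariant. If $g$ is affine on the pieces of a partition $a_0<\dots<a_k$, the class of $\sum_i\big(a_{i-1}\wedge a_i-g(a_{i-1})\wedge g(a_i)\big)$ in $(\ext^2A)_P$ does not change under subdivision, so it defines a homomorphism. With one-sided limits, the formula also applies to the $V$-type group, and sends the exchange of two adjacent intervals of lengths $s$ and $t$ to $2s\wedge t$. So that group is not finitely generated either, and such $\lambda$ have to be excluded from Theorem 3 of the preprint \cite{tanner}. This does not affect the result on derived subgroups quoted in the introduction.
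\end{rmk}

For rational slopes we use known results on metabelian groups. Let $\Sigma^c$ be the set of nonzero homomorphisms $\chi\colon P\to\RR$ such that $A$ is not finitely generated over the monoid $P_\chi=\{\chi\geq0\}$. Suppose that $A$ has finite rank. \AA berg \cite{aberg} proved that $\Gamma$ is of type $\FP_m$ if and only if $0$ is not a nonempty sum of at most $m$ elements of $\Sigma^c$. Meinert \cite{meinert} proved that, in that case, $A\rtimes P_\chi$ is of type $\FP_m$ for every $\chi\neq0$ which is not such a sum. By \cite{BS81}, the elements of $\Sigma^c$ are the nonzero restrictions to $P$ of the real valuations of the ring $A$. For $A\subseteq\QQ$, these are the positive multiples of the $v_q$, $q\in\Pi$.

\begin{proof}[Proof of Corollary \ref{rational}]
Condition (a) holds because $A_0$ is a nonzero ideal of $A\subseteq\QQ$, and (d) holds because $\ext^2A=0$. So $G$ is finitely generated. By \AA berg's theorem, the condition on the $v_q$ is (b). It remains to see that, for $n\geq2$, it implies (c) and (e).

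If (c) fails, Meinert's theorem writes $-\log$ as a positive combination of at most $n-1$ of the $v_q$. These take integer values and $\log$ is injective, so $P$ has rank at most $n-1$. Adding the identity $\log=\sum_{q\in\Pi}(\log q)v_q$, we find that $0$ is in the convex hull of the $v_q$. By Carath\'eodory's theorem it is in the convex hull of at most $n$ of them, a contradiction.

Now, by Lemma \ref{small}, for each $q\in\Pi$ there is $p=u/w<1$ in $P$, in lowest terms, with $q$ dividing $w$. Lowering the denominator one power of $w$ at a time, we see that every element of $\ZZ[1/w]$ is congruent modulo $\ZZ$ to a finite sum $\sum_{i\geq1}c_ip^i$ with integers $0\le c_i<w$. Such a sum is less than $w/(1-p)$. The ring $A$ is the sum of these finitely many groups $\ZZ[1/w]$. So there is a constant $c$ such that every $x\in A$ is an integer plus a sum of elements of $P$ of total at most $c$. If $x>c$, the integer is positive, and $x$ is a sum of elements of $P$. Every positive element of $A$ has a multiple by $P$ larger than $c$, so (e) holds.
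\end{proof}

For example, take distinct primes $q_0,\dots,q_n$ and let $P=\langle q_1/q_0,\dots,q_n/q_0\rangle$. Up to a scalar, the only linear relation among the $n+1$ valuations is that their sum is zero. The group $G$ is therefore of type $\FF_n$ and not of type $\FP_{n+1}$. The first member of this sequence, for the primes $2$ and $3$, is $F\left(\frac32\right)$.

\end{document}
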